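# Integrating out the higher modes for an arbitrary polynomial action

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnson-Freyd gave a terminating algebraic reduction of the integrals $\int f e^{s}$ when the leading form of the polynomial $s$ is nonsingular. We remove this hypothesis and prove bounds that depend only on the number $n$ of variables and the degree $d$ of $s$. Every observable reduces to one of degree at most $n(d-2)$. Every total derivative of degree $k$ has a primitive of degree at most $k+(n-1)d$. The first bound is optimal, and the second is asymptotically optimal in $d$. For homogeneous $s$ we obtain the optimal bound on primitives, which proves a conjecture of Dimca. We also determine exactly when a terminating reduction to a finite critical locus exists. As an application, the Betti numbers of arbitrary complex projective varieties can be computed in polynomial space.

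## 1. Introduction

Let $A=\mathbb C[x_1,\dots,x_n]$, and let $s\in A$ have degree $d\ge2$. For $g\in A^n$ put
$$\partial_{\rm cl}g=\sum_i g_i\,\partial_is,\qquad \operatorname{div}g=\sum_i\partial_ig_i,\qquad \partial=\partial_{\rm cl}+\operatorname{div}.$$
If the contour $\gamma$ produces no boundary terms, then $\int_\gamma fe^s\,\mathrm dx$ depends only on the class of $f$ in the Batalin–Vilkovisky (BV) homology $H_0=A/\partial A^n$. Its classical counterpart is the Jacobian ring $J=A/\partial_{\rm cl}A^n$, with projection $\tau:A\to J$.

The BV complex is, up to regrading, the complex $\Omega^\bullet$ of polynomial forms with differential $D=\mathrm d+\mathrm ds\wedge$. Write $H^p$ for its cohomology, so that $H^n=H_0$. The *weight* of a form is its total degree, where each $x_i$ and each $\mathrm dx_i$ counts $1$.

### Previous results

The main theorem of [JF] assumes that the leading form of $s$ defines a smooth projective hypersurface. For every degree-non-increasing splitting $\varphi$ of $\tau$, it constructs $\eta:A\to A^n$ such that $\partial_{\rm cl}\eta=1-\varphi\tau$ and $\operatorname{div}\eta$ lowers degree. The locally finite sum
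$$\tau\sum_{j\ge0}(-\operatorname{div}\eta)^j \tag{1}$$
then induces an isomorphism $H_0\to J$. (The minus sign, omitted in [JF], is required by these conventions.) The paper leaves open how to proceed when the leading form is singular.

The strongest results I know beyond that case are the following.

* **Good behaviour at infinity.** Newton filtrations handle convenient nondegenerate polynomials [K, AS]. For tame polynomials $\dim H_0=\dim J$ [B, DS], and Sabbah [S1] proved that the Brieskorn lattice of a cohomologically tame polynomial is free of finite rank.
* **Arbitrary $s$.** Dimca and Saito [DS] proved that, for a general fibre $X=s^{-1}(t)$,
$$H^p\cong\widetilde H^{p-1}(X,\mathbb C). \tag{2}$$
  The $D$-module methods of Oaku and Takayama [OT] compute such groups, with a truncation read from a $b$-function computed for the given input. For the ordinary de Rham cohomology of a smooth affine hypersurface, Scheiblechner [Sc3] bounded the degree of generating $p$-forms by $d^{O(pn)}$.
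* **Homogeneous $s$.** Generators of weight of order $nd$ come from comparing the Hodge and pole order filtrations [DD, Di]. Primitives are harder to bound. Dimca [Di] proved that there is a constant $r_s$ such that, in weights divisible by $d$, an exact $n$-form of weight at most $qd$ has a primitive of weight at most $(q+r_s-2)d$. He conjectured that $r_s\le n$. Lairez [L] bases his extension of Griffiths–Dwork reduction on this theorem and records the conjecture (with $n+1$ variables). Saito [Sa] treated projective hypersurfaces with isolated weighted homogeneous singularities. I know of no proof of the general conjecture.

### New results

**Theorem 1.** Let $s$ be any polynomial of degree $d\ge2$, and let $1\le p\le n$.

* **(a)** Every class in $H^p$ has a representative of weight at most $p(d-1)$.
* **(b)** Every $D$-exact $p$-form of weight at most $w$ has a primitive of weight at most $w+(p-1)d-1$.
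* **(c)** If $s$ is homogeneous, the bound in (b) improves to $w+(p-2)d$.

In particular, $H_0$ is spanned by polynomials of degree at most $n(d-2)$. Every $f\in\partial A^n$ equals $\partial g$ for some $g$ with
$$\deg g\le\deg f+(n-1)d. \tag{3}$$
For homogeneous $s$ one can take
$$\deg g\le \deg f+(n-2)d+1. \tag{4}$$

Part (c) contains Dimca's conjecture. Section 6 shows that $n(d-2)$ is optimal, and that (4) is attained for all $n\ge2$ and $d\ge3(n-1)$. It also shows that the term $(n-1)d$ in (3) cannot be lowered below $(n-1)(d-3)+1$. I do not determine the exact constant in (3).

Theorem 1 gives a reduction formula for every action, including actions with non-isolated critical points or critical points at infinity. Let $A^{(k)}$ denote the homogeneous polynomials of degree $k$. Put
$$M_k=\bigoplus_{j=k-d+1}^{k+(n-1)d}(A^{(j)})^n,\qquad R_k=\{(\partial g)^{(k)}: g\in M_k,\ \deg\partial g\le k\}\subseteq A^{(k)}.$$
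These spaces are computed by finite linear algebra in $nd$ consecutive degrees.

Call a subspace $V\subseteq A$ *admissible* if, for every $k$, the degree-$k$ components of its elements of degree at most $k$ form a complement to $R_k$. Gaussian elimination gives an admissible $V$ spanned by monomials.

**Theorem 2.** Let $s$ be any polynomial of degree $d\ge 2$, and let $V$ be admissible. Then all elements of $V$ have degree at most $n(d-2)$, and $V\to H_0$ is an isomorphism.

There are linear maps $\sigma:A\to V$ and $\eta:A\to A^n$ such that $\rho=1-\sigma-\partial\eta$ strictly lowers degree, and one can arrange $\eta(A^{(k)})\subseteq M_k$. Whenever $\rho$ strictly lowers degree, the unique representative in $V$ of the class of $f$ is
$$\tilde\tau(f)=\sigma\sum_{j=0}^{\deg f}\rho^jf,\qquad\text{and}\qquad f-\tilde\tau(f)=\partial\Big(\eta\sum_{j=0}^{\deg f}\rho^jf\Big). \tag{5}$$

In the situation of [JF], take $V=\varphi(J)$, $\sigma=\varphi\tau$, and the homotopy $\eta$ constructed there. Then $\rho=-\operatorname{div}\eta$, and (5) becomes (1).

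In general the target cannot be $J$. Broughton's polynomial $x^2y+x$ has $J=0$, but its general fibre is $\mathbb C^*$, so $\dim H_0=1$. The next theorem shows that this difference of dimensions is the only obstruction.

**Theorem 3.** Suppose $\mu=\dim J<\infty$. The following are equivalent.

1. $\dim H_0=\mu$.
2. There are a linear splitting $\varphi$ of $\tau$ and a linear map $\eta$ with $\partial_{\rm cl}\eta=1-\varphi\tau$ such that $\operatorname{div}\eta$ is locally nilpotent.

For any such $\varphi$ and $\eta$, formula (1) induces an isomorphism $H_0\to J$.

By [B] and (2), condition 1 holds whenever $\|\operatorname{grad}s\|$ is bounded away from zero outside a compact set. So the homotopy sought in [JF] exists, for a suitable splitting, whenever $s$ has no critical points at infinity in this sense.

**Corollary 4.** The Betti numbers of an arbitrary complex projective variety, given by integer equations, can be computed in polynomial space, and hence in single exponential time. The same holds for the compactly supported Betti numbers of an arbitrary complex affine variety.

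Scheiblechner proved such an upper bound for *smooth* projective varieties [Sc2]. He also proved that the general projective problem is PSPACE-hard [Sc1]. Corollary 4 matches that lower bound.

**Method.** We work with logarithmic forms on a resolution and push them down to $\mathbb P^n$. This is inspired by the comparison of filtrations in [DD] and uses the twisted logarithmic complexes of Yu [Y]. For (b), we choose the complex to fit the given exact form and push down a primitive. For (a), Hodge symmetry gives the bound up to an error $d$, and the standard tensor power trick removes the error.

## 2. Logarithmic complexes and a trace map

Let $U=\mathbb C^n$, and let $\Lambda\subset\mathbb P^n$ be the hyperplane at infinity. By Hironaka's theorem, choose a smooth projective $Y$ and a morphism $\pi:Y\to\mathbb P^n$ such that:

* $\pi$ is an isomorphism over $U$;
* $S=Y\setminus U$ is a reduced simple normal crossing divisor;
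* $s$ extends to a morphism $\bar s:Y\to\mathbb P^1$.

Put $L=\pi^*\Lambda$ and $P=\bar s^*(\infty)$, and let $\Lambda'$ be the strict transform of $\Lambda$. Then
$$L\ge S,\qquad \Lambda'\le P\le dL. \tag{6}$$

The form $\mathrm ds$ is a section of $\Omega^1_Y(\log S)(P)$. As such it vanishes nowhere on $P$, since $1/s$ is a local equation of $P$ and $\mathrm ds/s$ has nonzero residue along each component of $P$.

Let $j:U\to Y$ be the inclusion. For a divisor $E$ supported on $S$, define a subcomplex of $(j_*\Omega_U^\bullet,D)$ by
$$K(E)^q=\Omega^q_Y(\log S)(E+qP).$$
The following lemma is essentially in [Y, §1].

**Lemma 5.** Suppose $E$ has nonnegative coefficients along the components of $S$ not contained in $P$. Then the natural map $\mathbb H^p(Y,K(E))\to H^p$ is an isomorphism.

*Proof.* Let $C$ be a component of $P$. Exterior differentiation preserves $\Omega_Y^\bullet(\log S)(E')$ for every $E'$ supported on $S$. It therefore induces zero on $K(E+C)/K(E)$. This quotient is then the Koszul complex on $C$ of the nowhere vanishing section $\mathrm ds$, tensored with a line bundle, so it is acyclic. Iterating and passing to the limit shows that $K(E)\to K(E)(*P)$ is a quasi-isomorphism.

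Now let $C$ be a component of $S$ not contained in $P$, with coefficient $e\ge0$ in $E$. Choose local coordinates adapted to $S$ with $C=\{u=0\}$, and put $\xi=u\partial_u$. Contraction $\iota_\xi$ acts on $K(E+C)(*P)/K(E)(*P)$, and
$$D\iota_\xi+\iota_\xi D=\mathrm{Lie}_\xi+\xi(s).$$
Since $\xi(s)\in u\,\mathcal O_Y(*P)$, the right side acts on this quotient as the nonzero scalar $-(e+1)$. So this quotient is also acyclic.

Passing to the limit again, $K(E)\to j_*\Omega_U^\bullet$ is a quasi-isomorphism of Zariski sheaves. Both $j$ and $U$ are affine, so the target has hypercohomology $H^\bullet$. ∎

The forms $\mathrm dx_1,\dots,\mathrm dx_n$ are a global frame of $\Omega^1_{\mathbb P^n}(\log\Lambda)(\Lambda)$. Hence
$$\Omega^q_{\mathbb P^n}(\log\Lambda)(w\Lambda)\cong\mathcal O(w-q)^{\oplus\binom nq},$$
and the global sections of this bundle are the $q$-forms of weight at most $w$.

Fix integers $k,a$ with $0\le a\le n$ and $k+ad\ge0$. Define a complex $\mathcal W$ with differential $D$ by
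$$\mathcal W^q=\Omega^q_{\mathbb P^n}(\log\Lambda)((k+qd)\Lambda)\quad(q\ge a),\qquad \mathcal W^q=0\quad(q<a).$$
Let $W(k,a)\subset\Omega^\bullet$ be its complex of global sections. Each $\mathcal W^q$ is a sum of line bundles of degree at least $-n$, so it has no higher cohomology. Thus
$$\mathbb H^p(\mathbb P^n,\mathcal W)=H^p(W(k,a)). \tag{7}$$

**Lemma 6 (trace).** Let $\mathcal K\subset j_*\Omega^\bullet_U$ be a subcomplex with $\mathcal K^q=0$ for $q<a$ and $\mathcal K^q=\Omega_Y^q(\log S)(E_q)$ for $q\ge a$. Put
$$\Delta_q=(k+qd+1)L-E_q.$$
Assume $\Delta_q\ge S$ for $q\ge\max(a,1)$. If $a=0$, assume also $\Delta_0\ge\Lambda'$. Then there is a linear map
$$\operatorname{Tr}:\mathbb H^p(Y,\mathcal K)\to H^p(W(k,a))$$
with the following properties.

* **(i)** If a closed form $\omega\in W(k,a)^p$ is also a section of $\mathcal K^p$, then $\operatorname{Tr}[\omega]=[\omega]$.
* **(ii)** The map $\operatorname{Tr}$ commutes with the natural maps of both sides to $H^p$.

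*Proof.* By GAGA, applied termwise, both hypercohomologies can be computed analytically. From here on, $\mathrm d$ also denotes the full exterior derivative on smooth forms.

On $Y$, use the total complex of smooth $\mathcal K^q$-valued $(0,i)$-forms. Viewed as forms on $U$, these have differential $\nabla=\mathrm d+\mathrm ds\wedge$.

On $\mathbb P^n$, use the Dolbeault resolutions by $\mathcal W^q$-valued $(0,i)$-currents. Such a current is a continuous functional on the smooth $(0,n-i)$-forms with values in
$$\mathcal T^{n-q}=\Omega^{n-q}_{\mathbb P^n}(\log\Lambda)\big(-(k+qd+1)\Lambda\big),$$
since this bundle is $\mathcal Hom(\mathcal W^q,\Omega^n_{\mathbb P^n})$ for $q\ge a$. We let it act by zero on test forms of other bidegrees. The differential of a current $c$ of total degree $m$ is
$$(\nabla c)(\phi)=(-1)^{m+1}c(\nabla^-\phi),\qquad\nabla^-=\mathrm d-\mathrm ds\wedge.$$

Let $\alpha$ be a smooth $\mathcal K^q$-valued form. We claim that $\alpha\wedge\pi^*\phi$ is smooth on all of $Y$ whenever $\phi$ has values in $\mathcal T^{n-q}$ or $\mathcal T^{n-q-1}$. Logarithmic forms pull back to logarithmic forms, and there are three cases.

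* Suppose $q\ge1$ and $\phi$ has values in $\mathcal T^{n-q}$. The product has values in $\Omega^n_Y(\log S)(-\Delta_q)\subseteq\Omega^n_Y$.
* Suppose $\phi$ has values in $\mathcal T^{n-q-1}$. The product has values in $\Omega^{n-1}_Y(\log S)(-\Delta_q-dL)\subseteq\Omega_Y^{n-1}$.
* Suppose $q=0$ and $\phi$ has values in $\mathcal T^n$. Write a local generator of $\Omega^n_{\mathbb P^n}(\log\Lambda)$ as $\frac{\mathrm dz}z\wedge\beta$ with $\beta$ holomorphic. Along an exceptional component $C$, the residue of its pullback is a multiple of $\pi^*\beta|_C$. This vanishes because $\dim\pi(C)<n-1$. So the pullback lies in $\Omega^n_Y(\Lambda')$, and the product has values in $\Omega_Y^n(\Lambda'-\Delta_0)\subseteq\Omega^n_Y$.

We may therefore define a current by
$$(\pi_*\alpha)(\phi)=\int_Y\alpha\wedge\pi^*\phi.$$
If $\deg\alpha+\deg\phi=2n-1$, the product has only components of types $(n,n-1)$ and $(n-1,n)$. Both are smooth by the claim. Stokes' theorem and the identity
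$$\mathrm d(\alpha\wedge\pi^*\phi)=\nabla\alpha\wedge\pi^*\phi+(-1)^{\deg\alpha}\alpha\wedge\pi^*\nabla^-\phi$$
show that $\pi_*$ is a chain map. Together with (7), this defines $\operatorname{Tr}$. Property (i) holds because the integrals can be taken over $U$.

For (ii), let $c\in\mathbb H^p(Y,\mathcal K)$, and represent its image in $H^p$ by a closed polynomial form $\omega$. Choose $N\ge\max(k,0)$ so large that $\mathcal K\subseteq K(NL)$ and that $\omega$ belongs to both $K(NL)$ and $W(N,0)$.

By (6), $K(NL)$ satisfies the hypotheses of the lemma with $(k,a)=(N,0)$. The two trace maps are given by the same integral, so they commute with the inclusions. By Lemma 5, $c$ maps to $[\omega]$ in $\mathbb H^p(Y,K(NL))$. By (i), $\operatorname{Tr}c$ then maps to $[\omega]$ in $H^p(W(N,0))$, and hence in $H^p$. ∎

## 3. Primitives: proof of Theorem 1(b) and (c)

Let $\omega\ne0$ be an exact $p$-form of weight at most $w$. Then $w\ge p\ge1$. Take
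$$\mathcal K=K(wL-pP),\qquad a=0,\qquad k=w-1.$$
We have $\mathcal K^p=\Omega_Y^p(\log S)(wL)$, so $\omega$ is a section of $\mathcal K^p$. It also lies in $W(w-1,0)$. Since $\omega$ is exact, Lemma 5 gives $[\omega]=0$ in $\mathbb H^p(Y,\mathcal K)$.

The divisors in Lemma 6 are
$$\Delta_q=q(dL-P)+pP.$$
By (6), $\Delta_0=pP\ge\Lambda'$. For $q\ge1$ we have $\Delta_q\ge(dL-P)+P\ge S$. Lemma 6(i) now gives $[\omega]=0$ in $H^p(W(w-1,0))$. That is, $\omega$ has a primitive of weight at most $w-1+(p-1)d$. This proves (b).

If $s$ is homogeneous, then $D$ preserves weights modulo $d$. We may therefore assume that all weights occurring in $\omega$ are congruent to its top weight $w'\le w$. Apply (b), and project the primitive to the same residue class. Its weights are at most $w'+(p-1)d-1$ and congruent to $w'$, so they are at most $w'+(p-2)d$. This proves (c). ∎

**Remark.** The exponential isomorphism [L, §2] translates (c) into a statement about rational functions. Let $s$ be homogeneous and $n\ge2$. If $f/s^q$ is homogeneous of degree $-n$ and lies in $\sum_i\partial_iA[1/s]$, then it equals $\sum_i\partial_i(b_i/s^{q+n-2})$ with $b_i\in A$.

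## 4. Representatives: proof of Theorem 1(a)

For an integer $a\ge0$, let $\mathcal F^a$ be the complex with terms $\Omega_Y^q(\log S)((q-a)P)$ for $q\ge a$, and zero for $q<a$. Let $F^aH^p$ be the image of $\mathbb H^p(Y,\mathcal F^a)$ in $H^p$. This is Yu's irregular Hodge filtration at integer indices. By Lemma 5, $F^0H^p=H^p$, and clearly $F^aH^p=0$ for $a>p$.

Apply Lemma 6 to $\mathcal F^a$ with $k=-ad$. Here $\Delta_q=L+(q-a)(dL-P)\ge S$. Property (ii) gives:
$$\text{every class in }F^aH^p\text{ has a representative of weight at most }(p-a)d. \tag{8}$$
A nonzero $p$-form has weight at least $p$. Therefore
$$F^aH^p\ne0\ \Longrightarrow\ a\le p-p/d. \tag{9}$$

We use (2) and the following two published results.

* **Deligne [De, §3.2].** For a smooth variety $Z$ with a smooth projective normal crossing compactification, the logarithmic Hodge–de Rham spectral sequence degenerates at $E_1$. The mixed Hodge numbers of $H^m(Z)$ satisfy $h^{a,b}=h^{b,a}$, and they vanish unless $a+b\ge m$.
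* **Esnault–Sabbah–Yu [ESY, Theorem 1.2.2 and §1.4].** One has $F^aH^p/F^{a+1}H^p\cong H^{p-a}(Y,\Omega^a_s)$, where
$$\Omega_s^a=\ker\big(\mathrm ds\wedge:\Omega_Y^a(\log S)\to\Omega_Y^{a+1}(\log S)(P)|_P\big).$$

The next comparison is known in substance; compare Saito's appendix to [ESY]. We include a derivation.

**Lemma 7.** For $p\ge2$ and a general fibre $X$ of $s$, one has $\dim\operatorname{gr}_F^aH^p=\dim\operatorname{gr}^a_FH^{p-1}(X)$ for all $a$.

*Proof.* Let $\mathcal E^a$ be the cokernel of
$$\mathrm ds\wedge:\Omega_Y^{a-1}(\log S)(-P)\to\Omega_Y^a(\log S).$$
Near $P$, the Koszul complex of $\mathrm ds$ is locally split exact. So $\mathcal E^a$ is locally free there, and we have an exact sequence
$$0\to\Omega^a_s\to\Omega^a_Y(\log S)\to\mathcal E^a|_P\to0.$$
Since $U$ is contractible, Deligne's theorem gives $H^i(Y,\Omega_Y^a(\log S))=0$ for $a+i>0$. Hence, for $p\ge 2$,
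$$\operatorname{gr}_F^aH^p\cong H^{p-1-a}(P,\mathcal E^a|_P).$$

The sheaf $\mathcal E^a$ is flat over a neighbourhood of $\infty\in\mathbb P^1$. On a general fibre $Y_t$ of $\bar s$, it restricts to $\Omega^a_{Y_t}(\log(S\cap Y_t))$. Semicontinuity and Deligne's theorem give
$$\dim\operatorname{gr}_F^aH^p\ge\dim\operatorname{gr}_F^aH^{p-1}(X).$$
By (2), the two sides have the same sum over $a$. So equality holds for every $a$. ∎

**A bound with error $d$.** Suppose $p\ge2$ and $H^p\neq0$. Let $a$ be the least index with $\operatorname{gr}^a_FH^p\ne0$, so that $F^aH^p=H^p$.

By Lemma 7, some Hodge number $h^{a,b}$ of $H^{p-1}(X)$ is nonzero. Then $a+b\ge p-1$ and $h^{b,a}\ne0$. Lemma 7 gives $F^bH^p\ne0$, and (9) gives $b\le p-p/d$. Thus $a\ge p/d-1$. By (8):
$$\text{for }p\ge2,\text{ every class in }H^p\text{ has a representative of weight at most }p(d-1)+d. \tag{10}$$
This holds for every polynomial of degree $d$ in any number of variables.

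**Removing the error.** Let $p\ge1$ and $H^p\ne0$. Let $w$ be the least integer such that every class in $H^p$ has a representative of weight at most $w$. It exists because $H^p$ is finite-dimensional.

Choose a closed $p$-form $\omega$ that is not the sum of an exact form and a form of weight less than $w$. Choose a linear functional $I$ on $\Omega^p$ with $I(\omega)=1$ that vanishes on exact forms and on forms of weight less than $w$. Extend $I$ by zero to forms of other degrees.

Consider the polynomial $s(x^{(1)})+\dots+s(x^{(N)})$ in $N$ disjoint sets of variables, where $N>d$. It has degree $d$, and its twisted de Rham complex is $(\Omega^\bullet,D)^{\otimes N}$.

The functional $I^{\otimes N}$ vanishes on exact forms. It also vanishes on monomial forms of weight less than $Nw$, since some factor of such a form has weight less than $w$. But it takes the value $1$ on the closed $Np$-form $\omega^{\otimes N}$. Applying (10) to the class of this form gives
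$$Nw\le Np(d-1)+d.$$
Since $N>d$ and $w$ is an integer, $w\le p(d-1)$. ∎

## 5. The reduction formulas

### Proof of Theorem 2

Let $f\in\partial A^n$ have degree at most $k$. By (3), $f=\partial g$ with $\deg g\le k+(n-1)d$. Discarding the components of $g$ of degree at most $k-d$ changes $\partial g$ only in degrees below $k$. Therefore $f^{(k)}\in R_k$.

So $R_k$ consists of the degree-$k$ components of *all* total derivatives of degree at most $k$. This has two consequences.

* We have $V\cap\partial A^n=0$. Indeed, the leading form of a nonzero element of degree $k$ in the intersection would lie both in $R_k$ and in a complement of $R_k$.
* By Theorem 1(a), $R_k=A^{(k)}$ for $k>n(d-2)$. So $V$ has no element of such a degree.

For each monomial $f$ of degree $k$, admissibility lets us solve the finite linear system
$$f\equiv\sigma f+\partial\eta f\pmod{\text{degree}<k},\qquad \sigma f\in V,\quad\eta f\in M_k.$$
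Extend $\sigma$ and $\eta$ linearly. Then $\rho$ strictly lowers degree.

For any pair $\sigma,\eta$ with this last property, $\rho^{\deg f+1}f=0$, and so
$$f=(1-\rho)\sum_{j=0}^{\deg f}\rho^jf=(\sigma+\partial\eta)\sum_{j=0}^{\deg f}\rho^jf. \tag{11}$$
This proves $A=V\oplus\partial A^n$ and formula (5). ∎

### Proof of Theorem 3

Put $\partial_\hbar=\partial_{\rm cl}+\hbar\operatorname{div}$, acting on the whole BV complex, and define
$$G_0=A[\hbar]/\partial_\hbar(A[\hbar]^n),\qquad G=G_0[\hbar^{-1}].$$
We use the standard fact that, for every $s$, the module $G$ is free of finite rank over $\mathbb C[\hbar^{\pm1}]$. It holds because $G$ is the localized Fourier transform of the regular holonomic Gauss–Manin module; see [S1] and [S2, V.2]. Setting $\hbar=1$ shows that the rank is $h=\dim H_0$.

**The inequality $h\ge\mu$.** First, $G_0$ has no $\hbar$-torsion. Suppose $\hbar f=\partial_\hbar g$. Then $\partial_{\rm cl}(g|_{\hbar=0})=0$. Since $\dim J<\infty$, the Koszul complex has no higher homology, so $g|_{\hbar=0}=\partial_{\rm cl}c$ for a bivector $c$. Writing $g-\partial_\hbar c=\hbar g'$ gives $f=\partial_\hbar g'$.

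Thus $G_0\subseteq G$. Since $G_0/\hbar G_0=J$, the completion $\widehat G_0$ is free of rank $\mu$ over $\mathbb C[[\hbar]]$, with a basis coming from $G_0$. The natural map
$$G\otimes_{\mathbb C[\hbar^{\pm1}]}\mathbb C((\hbar))\to\widehat G_0[\hbar^{-1}] \tag{12}$$
is therefore surjective, and $h\ge\mu$.

**2 implies 1.** Take $\sigma=\varphi\tau$ and $\rho=-\operatorname{div}\eta$. Identity (11) holds with the locally finite sum over all $j\ge0$. It shows that $\varphi:J\to H_0$ is surjective. Since $h\ge\mu$, this map is bijective, and (11) shows that its inverse is given by (1).

**1 implies 2.** Now (12) is an isomorphism. Fix a basis $e_i$ of $G$. The preimage of $\widehat G_0$ under (12) is a lattice, so it lies in $\hbar^{-c}\bigoplus\mathbb C[[\hbar]]e_i$ for some $c$. Hence $G_0\subseteq\hbar^{-c}\bigoplus\mathbb C[\hbar]e_i$, and $G_0$ is free of rank $\mu$ over $\mathbb C[\hbar]$.

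The map $A\to G_0$ is surjective, because $\operatorname{div}$ is surjective and $\hbar\operatorname{div}g=-\partial_{\rm cl}g$ in $G_0$. Let $V\subset A$ be spanned by representatives of a basis of $G_0$. Then $\tau|_V$ is bijective. Let $\varphi$ be its inverse.

Define an increasing sequence of subspaces of $A$ by
$$N_0=0,\qquad N_{j+1}=V+\partial_{\rm cl}(\operatorname{div}^{-1}N_j).$$
These exhaust $A$. Indeed, any $f\in A$ can be written as
$$f=\sum_{j=0}^m\hbar^jv_j+\partial_\hbar\sum_{j=0}^m\hbar^jg_j,\qquad v_j\in V,\quad g_j\in A^n.$$
Comparing coefficients gives
$$\operatorname{div}g_m=0,\qquad -\operatorname{div}g_{j-1}=v_j+\partial_{\rm cl}g_j\quad(1\le j\le m),\qquad f=v_0+\partial_{\rm cl}g_0.$$
By descending induction $\operatorname{div}g_j\in N_{m-j}$, so $f\in N_{m+1}$.

Choose a basis of $A$ adapted to the $N_j$. For each basis element $f\in N_{j+1}\setminus N_j$, write $f=v+\partial_{\rm cl}g$ with $v\in V$ and $\operatorname{div}g\in N_j$, and set $\eta f=g$. Necessarily $v=\varphi\tau f$. Thus $\partial_{\rm cl}\eta=1-\varphi\tau$ and $\operatorname{div}\eta(N_{j+1})\subseteq N_j$, which gives local nilpotence. ∎

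## 6. Sharpness

For $s=\sum x_i^d$, the space $H_0$ is isomorphic to $A/(x_1^{d-1},\dots,x_n^{d-1})$ as a filtered space [JF]. So the degree $n(d-2)$ is needed.

For the bounds on primitives, let $n=m+1\ge2$ and $d\ge3$. Use variables $t,y_1,\dots,y_m$, and put
$$\ell=\sum_iy_i,\qquad s=t\sum_iy_i^{d-1}+\ell^e,\qquad e\in\{1,d\}.$$
Write $D_t=\partial_t+s_t$ and $D_i=\partial_{y_i}+s_{y_i}$. These operators commute.

**Proposition 8.** Suppose $f\in\mathbb C[t]$ has degree $k\ge m$ and $f=D_tg+\sum_iD_ig_i$. Then
$$\deg g\ge k+1+e\left\lfloor \frac{m(d-3)}e\right\rfloor.$$

Such $f$ exist because $H_0$ is finite-dimensional. They exist even with all exponents in a prescribed residue class modulo $d$.

For $e=1$ the lower bound is $k+(n-1)(d-3)+1$. For $e=d\ge3m$, the action is homogeneous and the lower bound is $k+(n-2)d+1$, which equals (4). In particular, Dimca's bound is optimal for every $n\ge 2$.

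*Proof.* Put $B=\mathbb C[t^{\pm1},y]$, $Q=\sum_iD_iB$, and $\mathfrak a=(y_1^{d-2},\dots,y_m^{d-2})\subset\mathbb C[y]$. Leading coefficients are taken with respect to $t$.

*The leading coefficient of every nonzero $u\in Q$ lies in $\mathfrak a$.* Write $u=\sum D_ib_i$ with $\nu=\max\deg_tb_i$ as small as possible. The coefficient of $t^{\nu+1}$ in $u$ is $(d-1)\sum y_i^{d-2}b_{i,\nu}$, where $b_{i,\nu}$ is the coefficient of $t^\nu$ in $b_i$. It suffices to show that this is nonzero. If it vanished, Koszul exactness would give
$$b_{i,\nu}=(d-1)\sum_jy_j^{d-2}c_{ij},\qquad c_{ij}=-c_{ji}.$$
Subtracting $\sum_jD_j(t^{\nu-1}c_{ij})$ from $b_i$ would then lower $\nu$ without changing $u$.

Next put $\theta=\sum y_i\partial_{y_i}$ and
$$T=t\partial_t-\frac{\theta+m+e\ell^e}{d-1}.$$
Direct calculation gives $Tg=tD_tg-\frac1{d-1}\sum_iD_i(y_ig)$. Therefore $Tg-tf\in Q$, and this remains true if $g$ is changed modulo $Q$. Since $1\notin\mathfrak a$, every such $g$ has $t$-degree $r\ge k+1$.

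Let $\gamma$ be the leading coefficient of $g$. If $\gamma\in\mathfrak a$, write $\gamma=(d-1)\sum y_i^{d-2}h_i$ with $\deg h_i\le\deg\gamma-d+2$, and subtract $\sum D_i(t^{r-1}h_i)$ from $g$. This lowers $r$. It does not raise the total degree, because $e\le d$. After finitely many steps we may assume $\gamma\notin\mathfrak a$.

On $\mathbb C[y]/\mathfrak a$, the operator
$$T_r=r-\frac{\theta+m+e\ell^e}{d-1}$$
is triangular with respect to degree. Its diagonal entries are $r-(j+m)/(d-1)$ for $0\le j\le m(d-3)$. These are positive, so $T_r$ is invertible.

Now look at the coefficient of $t^r$ in $Tg-tf$. It lies in $\mathfrak a$, which forces $r=k+1$ and makes $T_r\gamma$ a nonzero constant modulo $\mathfrak a$. Solving recursively gives
$$\gamma\equiv\sum_jc_j\ell^{ej}\pmod{\mathfrak a},\qquad\text{with every }c_j\ne0.$$
Finally, $\ell^i\notin\mathfrak a$ for $i\le m(d-3)$. Hence $\deg\gamma\ge e\lfloor m(d-3)/e\rfloor$, and $\deg g\ge r+\deg\gamma$ gives the claim. ∎

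## 7. Proof of Corollary 4

Let $1\le p\le n$, and put $w=p(d-1)$ and $w'=w+(p-1)d-1$. With subscripts denoting weight, Theorem 1 gives
$$H^p=\frac{\ker(D|\Omega^p_{\le w})}{\Omega^p_{\le w}\cap D\Omega^{p-1}_{\le w'}}.$$
Hence $\dim H^p$ is determined by the ranks of three maps:

* $D$ on $\Omega^p_{\le w}$;
* $D$ on $\Omega^{p-1}_{\le w'}$;
* the second map followed by projection to weights greater than $w$.

Their matrices have size $d^{O(n)}$. For $s$ with integer coefficients, each entry is computable in polynomial time from $s$ and the indexing monomials. The rank of an integer matrix is computable in uniform NC, and hence in space polylogarithmic in its total size [BGH, M]. Recomputing entries when needed, we obtain $\dim H^p$ in polynomial space.

Let $Z=\{f_1=\dots=f_r=0\}\subset\mathbb C^m$. We may assume some $f_j$ is nonconstant. Following Dwork's classical device, take
$$s=\sum_jy_jf_j(x).$$
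For $t\ne0$, the fibre $s^{-1}(t)$ is an affine-space bundle over $\mathbb C^m\setminus Z$. By (2) and Alexander duality,
$$H^p\cong\widetilde H^{p-1}(\mathbb C^m\setminus Z)\cong H_c^{2m-p}(Z)^*.$$
This proves the affine assertion.

Let $Z\subseteq\mathbb P^m$ be defined by homogeneous polynomials $f_j$ of positive degree. Following Jouanolou, let $\widetilde Z$ be the affine variety of $(m+1)\times(m+1)$ matrices $M$ such that $M^2=M$, $\operatorname{tr}M=1$, and every $f_j$ vanishes on every column of $M$. Its description has polynomial size. The map $M\mapsto\operatorname{im}M$ makes $\widetilde Z$ an affine $\mathbb C^m$-bundle over $Z$. Thus $H^i(Z)\cong H_c^{i+2m}(\widetilde Z)$, and the affine case applies. ∎

## References

* [AS] A. Adolphson, S. Sperber, *Exponential sums and Newton polyhedra: cohomology and estimates*, Ann. of Math. 130 (1989).
* [B] S. A. Broughton, *Milnor numbers and the topology of polynomial hypersurfaces*, Invent. Math. 92 (1988).
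* [BGH] A. Borodin, J. von zur Gathen, J. Hopcroft, *Fast parallel matrix and GCD computations*, Inform. and Control 52 (1982).
* [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
* [DD] P. Deligne, A. Dimca, *Filtrations de Hodge et par l'ordre du pôle pour les hypersurfaces singulières*, Ann. Sci. ENS 23 (1990).
* [Di] A. Dimca, *On the de Rham cohomology of a hypersurface complement*, Amer. J. Math. 113 (1991).
* [DS] A. Dimca, M. Saito, *On the cohomology of a general fiber of a polynomial map*, Compositio Math. 85 (1993).
* [ESY] H. Esnault, C. Sabbah, J.-D. Yu, *$E_1$-degeneration of the irregular Hodge filtration*, with an appendix by M. Saito, J. reine angew. Math. 729 (2017); arXiv:1302.4537.
* [JF] T. Johnson-Freyd, *Homological perturbation theory for nonperturbative integrals*, arXiv:1206.5319.
* [K] A. G. Kouchnirenko, *Polyèdres de Newton et nombres de Milnor*, Invent. Math. 32 (1976).
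* [L] P. Lairez, *Computing periods of rational integrals*, Math. Comp. 85 (2016); arXiv:1404.5069.
* [M] K. Mulmuley, *A fast parallel algorithm to compute the rank of a matrix over an arbitrary field*, Combinatorica 7 (1987).
* [OT] T. Oaku, N. Takayama, *An algorithm for de Rham cohomology groups of the complement of an affine variety via $D$-module computation*, J. Pure Appl. Algebra 139 (1999).
* [S1] C. Sabbah, *Hypergeometric periods for a tame polynomial*, Port. Math. 63 (2006).
* [S2] C. Sabbah, *Isomonodromic Deformations and Frobenius Manifolds*, Springer, 2007.
* [Sa] M. Saito, *Bernstein–Sato polynomials for projective hypersurfaces with weighted homogeneous isolated singularities*, arXiv:1609.04801.
* [Sc1] P. Scheiblechner, *On the complexity of deciding connectedness and computing Betti numbers of a complex algebraic variety*, J. Complexity 23 (2007).
* [Sc2] P. Scheiblechner, *Castelnuovo–Mumford regularity and computing the de Rham cohomology of smooth projective varieties*, arXiv:0905.2212.
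* [Sc3] P. Scheiblechner, *Effective de Rham cohomology – the hypersurface case*, arXiv:1112.2489.
* [Y] J.-D. Yu, *Irregular Hodge filtration on twisted de Rham cohomology*, Manuscripta Math. 144 (2014); arXiv:1203.2338.
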